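\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem{hypotheses}[equation]{Hypotheses}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Dsg}{D_{\mathrm{sg}}}
\newcommand{\Dgr}{D^{\mathrm{gr}}_{\mathrm{sg}}}
\newcommand{\Dper}{D^{\Z/2}_{\mathrm{sg}}}
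\newcommand{\Wedge}{\textstyle\bigwedge}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coh}{H}

\title[Kn\"orrer periodicity for dual linear sections]{Kn\"orrer periodicity for cones over dual linear sections of $\Gr(2,5)$ and the spinor tenfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an analogue of Kn\"orrer periodicity for Gorenstein isolated singularities that are not hypersurfaces. We show that the cones over orthogonal linear sections of the Grassmannian $\Gr(2,5)$, or of the spinor tenfold, have the same dg singularity category up to an even regrading. Consequently, among complex Gorenstein isolated singularities that are not complete intersections, the $2$-periodic singularity category determines neither the dimension, nor rationality, nor the isomorphism class in a fixed dimension.
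\end{abstract}

\maketitle

\section{Introduction}

We construct equivalences between the singularity categories of certain Gorenstein isolated singularities, none of which is a complete intersection. The model for such equivalences is Kn\"orrer periodicity~\cite{Knorrer}, which identifies the singularity categories of the hypersurfaces $f=0$ and $f+xy=0$. Further equivalences have been found between rings that are not Gorenstein~\cite{Kalck1,KK}. For Gorenstein singularities, Kalck~\cite{Kalck2} records that Kn\"orrer's are the only known nontrivial ones (see also~\cite{Matsui}). He also proves that if a Gorenstein isolated singularity is singularly equivalent to a complete local $\C$-algebra of another dimension, then both are hypersurfaces~\cite[Corollary~1.6]{Kalck2}. So the question is whether Kn\"orrer periodicity has any counterpart for other Gorenstein singularities, and a counterpart which changes the dimension will have to change the cohomological grading as well. Here we show that there is one. It changes degrees by even integers, and is thus an equivalence for the $\Z/2$-grading that is customary in the theory of matrix factorizations.

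The geometry behind our examples is projective duality. The Grassmannian $\Gr(2,5)\subset\PP^9$ and the spinor tenfold in $\PP^{15}$ are isomorphic to their projective duals~\cite{Ein}. Mukai~\cite{Mukai3} and Kuznetsov~\cite{Kuz05,Kuz06} related their orthogonal linear sections, and Kuznetsov's results became basic examples of homological projective duality~\cite{Kuz07}. Together with Orlov's theorem~\cite{Orlov}, they show that the \emph{graded} singularity categories of the two cones have semiorthogonal decompositions with the same components. To compare the singularities themselves one needs an equivalence of the whole categories, and one needs to know what it does to the degree shift. The second point is essential: there are graded singular equivalences~\cite{HIMO} with no ungraded counterpart~\cite[Appendix]{Kalck1}.

To state our main result, let $X\subset\PP(V)$ be either of the two varieties, let $c\in\{3,5\}$ be its codimension, and let $X'\subset \PP(V^*)$ be its dual. Write $A$ and $A'$ for their homogeneous coordinate rings. A subspace $L\subset V$ determines the two cones
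\[
R=A/(L^\perp),\qquad R'=A'/(L).
\]
We call $L$ \emph{transverse} if $\dim R=\dim L-c$ and $\dim R'=\dim L^\perp-c$. We call it \emph{smooth} if in addition $X\cap\PP(L)$ and $X'\cap\PP(L^\perp)$ are smooth or empty. By Bertini's theorem, a general $L$ with $c\leq\dim L\leq \dim V-c$ is smooth.

The dg singularity category $\cS(R)$ of graded $R$-modules has morphisms graded by a cohomological degree $i$ and a weight $j$. We let $\cS(R)^\sigma$ be the result of regrading by the involution $\sigma(i,j)=(i+2j,-j)$. For the completion $\widehat R$, we let $\Dper(\widehat R)$ be the dg singularity category with its degrees reduced modulo $2$. We prove the following.

\medskip
\noindent
{\bf Theorem \ref{thm:main}}. {\em For every smooth $L$ there is a quasi-equivalence
\[
\cS(R)\ \simeq\ \cS(R')^\sigma .
\]
In particular, there is an exact equivalence $\Psi:\Dgr(R)\to\Dgr(R')$ with $\Psi\circ(1)\cong(-1)[2]\circ\Psi$, and $\Dper(\widehat R)$ is Morita equivalent to $\Dper(\widehat{R'})$.}
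\medskip

For example, the cone over a Fano threefold of genus $7$ is matched with the cone over a canonical curve of genus $7$. The first is a rational singularity of dimension $4$, and the second is a non-rational singularity of dimension $2$. Cones over Mukai dual K3 surfaces of degree $12$ give non-isomorphic singularities of the same dimension that are matched with each other.

We do not decide whether the $\Z$-graded dg singularity category determines a non-hypersurface Gorenstein isolated singularity, as it does for hypersurfaces of a given dimension by a theorem of Hua and Keller~\cite{HuaKeller}. The K3 example shows that the $2$-periodic form of this statement is false.

The proof of Theorem~\ref{thm:main} realizes $R$ and $R'$ as opposite corners of two Koszul dual algebras, each with two simple modules. Several of its ingredients are taken from earlier work. The factorization of the incidence form on $X\times X'$ comes from Kuznetsov's kernels~\cite{Kuz05,Kuz06}. Kn\"orrer periodicity is used to study homological projective duality in~\cite{BDFIK,Rennemo}. The description of a singularity category through a larger algebra follows Kalck and Yang~\cite{KY}. Our Koszul duality is parallel to the one between intersections of quadrics and graded Clifford algebras~\cite{BEH,Kapranov}. The step which makes the argument work is a comparison of the two extreme linear sections in Proposition~\ref{prop:cohom}. It proves Koszulity for all sections at once, with no use of full exceptional collections.

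Section~\ref{sec:prelim} contains the necessary facts about singularity categories. In Section~\ref{sec:pairs} we list the properties of $X$ and $X'$ that we use, and in Section~\ref{sec:koszul} we deduce Koszul duality from them. The main theorem is proved in Section~\ref{sec:equiv}. Corollaries~\ref{cor:dim} and~\ref{cor:K3} give the consequences for dimension, rationality and isomorphism type. Corollary~\ref{cor:dga} gives a $\Z$-graded equivalence with a finite dimensional dg algebra. Section~\ref{sec:examples} contains examples, and two computations with homogeneous bundles are left to the appendix.

Throughout, $k=\C$ and $\ot=\ot_k$. Modules are left modules unless we say otherwise. For a graded noetherian algebra $B$, we write $\gr B$ for the category of finitely generated graded modules, and $Y(j)$ for the twist with $Y(j)_m=Y_{j+m}$. The internal degree is called the \emph{weight}.

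\section{Singularity categories with weights}\label{sec:prelim}

\subsection{Weights and regrading}\label{sec:weights}
A \emph{weighted dg category} is a dg category whose morphism complexes are direct sums of subcomplexes indexed by a weight $j\in\Z$, such that weights add under composition. We write $\coh^{i,j}$ for cohomology in degree $i$ and weight $j$. Functors are required to preserve weights. A functor is a \emph{quasi-equivalence} if it is bijective on all $\coh^{i,j}$ and essentially surjective on $\coh^{0,0}$. The symbol $\simeq$ denotes a chain of quasi-equivalences.

For a graded algebra $B$, the complexes of graded $B$-modules form a weighted dg category $\cC(B)$, whose morphism complexes are spanned by the bihomogeneous maps. Suppose $R$ is commutative, graded and noetherian. We let $\cS(R)$ be the Drinfeld quotient~\cite{Drinfeld} of the subcategory of $\cC(R)$ of complexes with finitely generated total cohomology by the subcategory of perfect complexes. The contracting homotopies adjoined in this construction are given weight $0$. Then
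\[
\coh^{i,j}\cS(R)(Y,Z)=\Hom_{\Dgr(R)}(Y,Z(j)[i]),\qquad\text{where }\ \Dgr(R)=D^b(\gr R)/\mathrm{Perf}.
\]

\begin{definition}
Let $\sigma(i,j)=(i+2j,-j)$. For a weighted dg category $\cC$, we let $\cC^\sigma$ have the same objects, differentials and composition, and we move the morphisms of bidegree $(i,j)$ to bidegree $\sigma(i,j)$. For a graded algebra $B$, we let $B^\flat$ be the weighted dg algebra with zero differential which has $B_j$ in bidegree $(2j,-j)$.
\end{definition}

The map $\sigma$ is an additive involution which fixes $(1,0)$ and preserves the parity of $i$. So no signs arise in these definitions, and $(\cC^\sigma)^\op=(\cC^\op)^\sigma$. Regrading a weighted dg $B^\flat$-module by $\sigma$ produces a complex of graded $B$-modules. This identifies the weighted dg category of $B^\flat$-modules with $\cC(B)^\sigma$.

The \emph{folding} of a dg category is the $\Z/2$-graded dg category obtained by forgetting any weights and summing the components of even degree and of odd degree. Equivalently, one tensors with $k[u,u^{-1}]$, where $u$ has degree $2$. Folding preserves Morita equivalences, and
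\begin{equation}\label{eq:fold}
\cC\ \text{ and }\ \cC^\sigma\ \text{ have the same folding.}
\end{equation}
We define $\Dper(\widehat R)$ to be the folding of the usual dg singularity category $\Dsg(\widehat R)$.

The next lemma is standard; compare \cite[Appendix~A]{KMV}.

\begin{lemma}\label{lem:standard}
Let $R$ be a Gorenstein graded ring, generated by $R_1$ over $R_0=k$, with an isolated singularity.
\begin{enumerate}
\item The objects $k(j)$, $j\in\Z$, generate $\Dgr(R)$ as a thick subcategory.
\item After forgetting weights, $\cS(R)$ is Morita equivalent to $\Dsg(\widehat R)$.
\item There is a quasi-equivalence $\cS(R)^\op\simeq\cS(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\cite{Buchweitz}, every object is represented by a maximal Cohen--Macaulay module $Y$, and morphisms are given by Tate cohomology groups. These have finite length, since the singularity is isolated. So some homogeneous system of parameters $f_1,\dots,f_d$ acts by zero on $Y$ in $\Dgr(R)$. Then $Y$ is a summand of $Y/(f_1,\dots,f_d)Y$ in that category. The latter module has finite length, which proves (1). The same argument shows that $k$ generates $\Dsg(\widehat R)$.

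For graded modules, a Tate cohomology group is the direct sum of its homogeneous components. Having finite length, it is unchanged by completion. Hence $-\ot_R\widehat R$ is bijective on the cohomology of morphism complexes, and its image contains a generator. This proves (2). For (3), apply $\Hom_R(-,I)$, where $I$ is a bounded graded injective resolution of $R$.
\end{proof}

\subsection{Passing to a corner}
Next we describe $\Dgr(R)$ in terms of a larger algebra, in the manner of~\cite{KY}.

\begin{lemma}\label{lem:corner}
Let $R$ be as in Lemma~\ref{lem:standard}, and let $B$ be a graded $R$-algebra that is finitely generated as an $R$-module. Let $e\in B_0$ be an idempotent such that $R\to eBe$ is bijective and $S=B/BeB$ is one dimensional. Let $\cN\subset D^b(\gr B)$ be the thick subcategory generated by the twists of $Be$ and $S$.
\begin{enumerate}
\item The functor $Y\mapsto eY$ induces an equivalence $D^b(\gr B)/\cN\to\Dgr(R)$.
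\item If $S^\circ\in\gr B$ satisfies $eS^\circ\cong k$, then the twists of $Be$, $S$ and $S^\circ$ generate $D^b(\gr B)$ as a thick subcategory.
\end{enumerate}
\end{lemma}

\begin{proof}
The exact functor $Y\mapsto eY$ has the fully faithful left adjoint $Be\ot_R-$. It therefore identifies $\gr R$ with the quotient of $\gr B$ by the Serre subcategory of modules killed by $e$. These modules are the finite sums of twists of $S$. For any Serre subcategory $\mathcal B$ of an abelian category $\mathcal A$, one has $D^b(\mathcal A)/D^b_{\mathcal B}(\mathcal A)\cong D^b(\mathcal A/\mathcal B)$ by \cite[Theorem~3.2]{Miyachi}. So $D^b(\gr R)$ is the Verdier quotient of $D^b(\gr B)$ by the thick subcategory generated by the twists of $S$. Since $Be$ maps to $R$, we obtain (1).

The thick subcategories of $D^b(\gr B)$ that contain $\cN$ correspond to the thick subcategories of the quotient. Thus (2) follows from (1) and Lemma~\ref{lem:standard}(1).
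\end{proof}

\section{Dual pairs}\label{sec:pairs}

In this section we isolate the structure on which our proofs rely, and we produce it for the two varieties of the introduction.

\subsection{The hypotheses}
Let $V$ be a vector space of dimension $N=2r$, and fix an integer $c$ with $0<c\leq r$. Let $A$ and $A'$ be graded quotients of $\Sym V^*$ and $\Sym V$. Let $p_1,\dots,p_N$ be a basis of $V$ with dual basis $x_1,\dots,x_N$, and put
\[
w=\sum_i x_i\ot p_i\ \in A\ot A'.
\]

We consider a graded $A$-algebra $\Lambda$ and a graded $A'$-algebra $\Lambda'$, each with a decomposition $1=e_0+e_1$ into orthogonal idempotents of weight $0$. An element of $e_b\Lambda_je_a$ is said to have \emph{length} $2j+b-a$. Lengths add under multiplication, and we write $\Lambda^{(n)}$ for the span of the elements of length $n$. We use the same notation for $\Lambda'$. Linear forms act with length $2$.

\begin{hypotheses}\label{hyp}\leavevmode
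\begin{enumerate}
\item[(a)] The rings $A$ and $A'$ are Gorenstein of dimension $N-c$, with canonical modules $A(-r)$ and $A'(-r)$. The maps $A\to e_0\Lambda e_0$ and $A'\to e_1\Lambda'e_1$ are bijective.
\item[(b)] The algebra $\Lambda$ is a finitely generated maximal Cohen--Macaulay $A$-module, and $\Lambda\cong\Hom_A(\Lambda,A)$ as graded $\Lambda$-bimodules. Moreover $\Lambda^{(n)}=0$ for $n<0$, and $\Lambda^{(0)}=ke_0\oplus ke_1$. The same holds for $\Lambda'$ over $A'$.
\item[(c)] There are elements
\[
\tau_0\in e_1\Lambda^{(1)}e_0\ot e_1\Lambda'^{(1)}e_0,\qquad \tau_1\in e_0\Lambda^{(1)}e_1\ot e_0\Lambda'^{(1)}e_1
\]
with $\tau_1\tau_0=w(e_0\ot e_0)$ and $\tau_0\tau_1=w(e_1\ot e_1)$ in the algebra $\Lambda\ot\Lambda'$.
\end{enumerate}
\end{hypotheses}

We write $\tau=\tau_0+\tau_1$. Note that the two commutative rings in (a) sit at different idempotents.

For a subspace $L\subset V$ of dimension $\ell$, set
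\[
R=A/(L^\perp),\qquad R'=A'/(L),\qquad \Lambda_L=\Lambda\ot_AR,\qquad \Lambda'_L=\Lambda'\ot_{A'}R'.
\]
As in the introduction, $L$ is \emph{transverse} if $R$ and $R'$ have the dimensions
\[
d=\ell-c,\qquad d'=N-\ell-c.
\]
It is \emph{smooth} if in addition $R$ and $R'$ have isolated singularities. A general subspace with $c\leq\ell\leq N-c$ is transverse.

Let $L$ be transverse. A basis of $L^\perp$ is then a regular sequence on $A$ and on $\Lambda$, and a basis of $L$ is a regular sequence on $A'$ and on $\Lambda'$. So $R$ is Gorenstein and $\Lambda_L$ is a maximal Cohen--Macaulay $R$-module. Over a Gorenstein ring, duality for maximal Cohen--Macaulay modules commutes with reduction modulo a regular sequence. Hence
\begin{equation}\label{eq:symm}
\Lambda_L\cong\Hom_R(\Lambda_L,R)
\end{equation}
as graded bimodules. The same statements hold for $\Lambda'_L$.

\subsection{The Grassmannian and the spinor tenfold}\label{sec:two}
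In the first case, let $W$ be a vector space of dimension $5$ and let $V=\Wedge^2W^*$. We take $X=\Gr(2,W^*)\subset\PP(V)$ and $X'=\Gr(2,W)\subset\PP(V^*)$. Here $(r,c)=(5,3)$.

In the second case, let $W\cong W^*$ be a nondegenerate quadratic space of dimension $10$. Its two half-spin representations are dual to each other, and we call them $V$ and $V^*$. We take $X\subset\PP(V)$ and $X'\subset\PP(V^*)$ to be the two families of maximal isotropic subspaces of $W$. Here $(r,c)=(8,5)$.

In both cases $X$ is projectively normal with $\omega_X=\cO(-r)$, and so is $X'$. There are tautological subbundles $U\subset W^*\ot\cO_X$ and $U'\subset W\ot\cO_{X'}$, and hence a map of bundles
\[
\tau_0:\ \cO\boxtimes U'\longrightarrow W\ot\cO\longrightarrow U^*\boxtimes\cO
\]
on $X\times X'$. Its cokernel is the kernel used in~\cite{Kuz05,Kuz06}. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:bundles}
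Let $\mathcal E nd_0\,U$ be the bundle of traceless endomorphisms of $U$.
\begin{enumerate}
\item If $E$ is one of $\cO$, $U^*$, $U$, $\mathcal E nd_0\,U$, then $\coh^i(X,E(j))=0$ for all $j$ and all $0<i<\dim X$. Furthermore $\coh^0(X,E(j))=0$ for $j<0$, and for the last two bundles also for $j=0$. The same holds on $X'$.
\item There is a map $\tau_1:U^*\boxtimes\cO\to\cO(1)\boxtimes U'(1)$ whose compositions with $\tau_0$, in either order, are multiplication by $w$.
\end{enumerate}
\end{lemma}

Put $T_0=\cO_X$ and $T_1=U^*$, and put $T_0'=U'$ and $T_1'=\cO_{X'}$. We define algebras under composition by
\[
e_b\Lambda_je_a=\Hom_X(T_a,T_b(j)),\qquad e_b\Lambda'_je_a=\Hom_{X'}(T'_a,T'_b(j)).
\]

\begin{proposition}\label{prop:hyp}
In both cases, these algebras satisfy Hypotheses~\ref{hyp}.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bundles}(1), the ring $A$ is Cohen--Macaulay and $\Lambda$ is a maximal Cohen--Macaulay $A$-module. Since $\omega_X=\cO(-r)$, the canonical module of $A$ is $A(-r)$. The statements about $\coh^0$ in the lemma say that $\Lambda^{(n)}=0$ for $n<0$ and that $\Lambda^{(0)}=ke_0\oplus ke_1$. The trace form identifies the bundle $\mathcal E nd(T_0\oplus T_1)$ with its dual, as a bimodule over itself. Taking twisted global sections gives $\Lambda\cong\Hom_A(\Lambda,A)$. The same arguments apply on $X'$, so (a) and (b) hold.

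By the K\"unneth formula, the maps $\tau_0:T_0\boxtimes T_0'\to T_1\boxtimes T_1'$ and $\tau_1:T_1\boxtimes T_1'\to T_0(1)\boxtimes T_0'(1)$ are elements of the spaces in (c). So (c) is Lemma~\ref{lem:bundles}(2).
\end{proof}

\section{Koszul duality for linear sections}\label{sec:koszul}

From now on we assume Hypotheses~\ref{hyp}. We will show that $\Lambda_L$ and $\Lambda'_L$ are Koszul dual for every transverse $L$.

\subsection{A complex whose cohomology does not depend on the section}
Consider the $A\ot A'$-module
\[
F=(e_0\Lambda\ot e_0\Lambda')\oplus(e_1\Lambda\ot e_1\Lambda').
\]
We bigrade it by the lengths $(m,m')$ of the two tensor factors. Left multiplication by $\tau$ has bidegree $(1,1)$, and its square is $w$. Let $F_L$ be defined in the same way from $\Lambda_L$ and $\Lambda'_L$.

Choose the basis of $V$ so that $p_1,\dots,p_\ell$ span $L$. Then $x_{\ell+1},\dots,x_N$ span $L^\perp$, and
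\[
F_L=F/(p_1,\dots,p_\ell,x_{\ell+1},\dots,x_N)F.
\]
Each term of $w$ vanishes on $F_L$, so $(F_L,\tau)$ is a complex. The next lemma is a form of Kn\"orrer periodicity for the quadratic form $w$.

\begin{lemma}\label{lem:indep}
There is a bigraded vector space $\mathcal H$ such that, for every transverse $L$,
\[
\coh(F_L)_{(m,m')}\cong\mathcal H_{(m+\ell,\,m'-\ell)},\qquad \ell=\dim L .
\]
\end{lemma}

\begin{proof}
Let $C=\Wedge^\bullet V^*$, with $V^*$ in bidegree $(1,-1)$. Let $\xi_i$ be exterior multiplication by $x_i$ on $C$, and let $\iota_i$ be contraction with $p_i$. Let $\epsilon$ act on $F$ by $(-1)^m$. On $F\ot C$ we define
\[
D=\tau\ot 1+\sum_{i=1}^N\big(\epsilon x_i\ot\iota_i-\epsilon p_i\ot\xi_i\big).
\]
This operator has bidegree $(1,1)$ and does not depend on the basis. The sum squares to $-w$, and it anticommutes with $\tau\ot1$ because $\epsilon$ does. So $D^2=0$. Let $\mathcal H$ be the cohomology of $D$.

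Now fix a transverse $L$ and a basis adapted to it as above. For $J\subset\{1,\dots,N\}$, let $x_J\in C$ be the corresponding monomial, and set
\[
\kappa(x_J)=\#\{i\leq\ell: i\notin J\}+\#\{i>\ell: i\in J\}.
\]
Then $D=D_0+\tau\ot1+D_2$, where $D_2$ raises $\kappa$ by one and
\[
D_0=\sum_{i>\ell}\epsilon x_i\ot\iota_i-\sum_{i\leq\ell}\epsilon p_i\ot\xi_i
\]
lowers $\kappa$ by one. Up to signs, $(F\ot C,D_0)$ is the Koszul complex of the sequence $p_1,\dots,p_\ell,x_{\ell+1},\dots,x_N$ on $F$, with homological degree $\kappa$. By transversality this sequence is regular on $F$.

The only monomial with $\kappa=0$ is $x_{\{1,\dots,\ell\}}$, and it has bidegree $(\ell,-\ell)$. Let $\pi:F\ot C\to F_L$ take the coefficient of this monomial and reduce it to $F_L$. Then $\pi D_0=0$ and $\pi D_2=0$, so $\pi$ is a chain map.

Filter $F\ot C$ by the sum of $\kappa$ and the first component of the bidegree. The operators $D_0$, $\tau\ot1$ and $D_2$ raise this quantity by $0$, $1$ and $2$. Filter $F_L$ by $m+\ell$. The associated graded map of $\pi$ is the augmentation of the above Koszul complex, which is a quasi-isomorphism. Both filtrations are finite in each bidegree, so $\pi$ is a quasi-isomorphism.
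\end{proof}

\begin{proposition}\label{prop:cohom}
For every transverse $L$, the cohomology of $F_L$ is two dimensional, and it is concentrated in bidegree $(d',d)$.
\end{proposition}

\begin{proof}
Put $s=r-c$. Choose transverse subspaces $L_-$ of dimension $c$ and $L_+$ of dimension $N-c=c+2s$.

For $L_-$ the ring $R$ is an Artinian reduction of $A$. Its socle therefore has weight $-r+\dim A=s$. By~\eqref{eq:symm}, the space $\Lambda_{L_-}^{(n)}$ is dual to $\Lambda_{L_-}^{(2s-n)}$. It follows that $\Lambda_{L_-}^{(n)}=0$ for $n>2s$, and that $\dim\Lambda_{L_-}^{(2s)}=2$. In the same way, $\Lambda'^{(n)}_{L_+}=0$ for $n>2s$.

Suppose that $\coh(F_{L_-})_{(m,m')}\neq0$. Then
\[
m\leq 2s\qquad\text{and}\qquad m'\geq0.
\]
By Lemma~\ref{lem:indep} we also have $\coh(F_{L_+})_{(m-2s,\,m'+2s)}\neq0$, and so
\[
m-2s\geq0\qquad\text{and}\qquad m'+2s\leq2s.
\]
Hence $(m,m')=(2s,0)$. In this bidegree $F_{L_-}$ is isomorphic to $\Lambda_{L_-}^{(2s)}$, and it vanishes in the adjacent bidegrees $(2s-1,-1)$ and $(2s+1,1)$. So $\coh(F_{L_-})$ is two dimensional.

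For any other transverse $L$, Lemma~\ref{lem:indep} moves this cohomology to bidegree $(2s+c-\ell,\ell-c)=(d',d)$.
\end{proof}

\subsection{The Koszul resolution}
Fix a transverse $L$. To lighten the notation, write $B=\Lambda_L$ and $B'=\Lambda'_L$. Let $S_0,S_1$ be the one dimensional $B$-modules of weight $0$ with $e_aS_a=S_a$, and define $B'$-modules $S'_0,S'_1$ likewise.

We regard $F_L$ as a complex of finitely generated projective right $B$-modules, with the length $m'$ as cohomological degree. Its termwise $B$-dual is the complex
\[
G=G^0\oplus G^1,\qquad G^b=\bigoplus_{a\in\{0,1\}}\ \bigoplus_{j}\ Be_a\ot(e_aB'_je_b)^*.
\]
If $\tau=\sum\alpha\ot\alpha'$, then the differential of $G$ is
\[
\lambda\ot\phi\ \longmapsto\ \sum\lambda\alpha\ot\phi(\alpha'\cdot-).
\]
We place the generators $(e_aB'_je_b)^*$ in weight $j$ and in cohomological degree $-(2j+a)$. This differs from minus their length by the constant $b$ on $G^b$. The differential then has degree $1$ and weight $0$.

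The algebra $B'$ acts on the left of $G$ by $(\beta\phi)(y)=\phi(y\beta)$. This action commutes with the differential and with the action of $B$. An element of $B'_j$ acts with degree $2j$ and weight $-j$. So we have a homomorphism of weighted dg algebras
\begin{equation}\label{eq:action}
B'^\flat\longrightarrow\End_B(G).
\end{equation}

\begin{theorem}\label{thm:koszul}
For every transverse $L$, the complex $G^b$ is a minimal projective resolution of $S_b[b]$, and \eqref{eq:action} is a quasi-isomorphism. Both $B$ and $B'$ are Koszul algebras for the length grading. In particular, they are generated by $e_0$, $e_1$ and their elements of length one.
\end{theorem}

\begin{proof}
By~\eqref{eq:symm} we have $\Hom_B(P,B)\cong\Hom_R(P,R)$, naturally in the projective right $B$-module $P$. Thus, apart from the shift of $G^1$, the complex $G$ is $\Hom_R(F_L,R)$. The terms of $F_L$ are maximal Cohen--Macaulay and $R$ has finite injective dimension, so this complex computes $\RHom_R(F_L,R)$.

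By Proposition~\ref{prop:cohom}, the cohomology of $F_L$ lies in a single bidegree. So $F_L$ is quasi-isomorphic to $k^2[-d]$ as a complex of $R$-modules. Since $\RHom_R(k,R)\cong k[-d]$, the total cohomology of $G$ is two dimensional.

The top term of $G^b$ is $Be_b$, in degree $-b$. The entries of the differential have length one. So there is an augmentation $\varepsilon:G\to S_0\oplus S_1[1]$ that is surjective on cohomology. By the dimension count, it is a quasi-isomorphism. Hence $G^b$ is a minimal resolution of $S_b[b]$ that is linear for the length grading, and $B$ is Koszul.

Composition with $\varepsilon$ is a quasi-isomorphism from $\End_B(G)$ to $\Hom_B(G,S_0\oplus S_1[1])$. The latter complex has zero differential and is the graded double dual of $B'$. Its composite with~\eqref{eq:action} sends $\beta$ to the functional $\phi\mapsto\phi(\beta)$, so it is bijective. Thus~\eqref{eq:action} is a quasi-isomorphism.

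Finally, the isomorphisms in the second sentence of Hypothesis~\ref{hyp}(a) have not been used in this section, and the remaining hypotheses are symmetric in $\Lambda$ and $\Lambda'$. So $B'$ is Koszul as well.
\end{proof}

\section{Equivalences}\label{sec:equiv}

In this section $L$ is smooth, and we keep the notation $B$, $B'$ and $G$.

\subsection{The duality functor}
Every element of length one in $B$ lies in $e_1Be_0\oplus e_0Be_1$. So Theorem~\ref{thm:koszul} gives $B/Be_0B=S_1$, and similarly $B'/B'e_1B'=S_0'$. Lemma~\ref{lem:corner} therefore applies to $(B,e_0)$ and to $(B',e_1)$. Let
\[
\cN=\langle Be_0,\,S_1\rangle\subset D^b(\gr B),\qquad \cN'=\langle B'e_1,\,S_0'\rangle\subset D^b(\gr B')
\]
be the thick subcategories generated by all twists of the indicated modules. We obtain equivalences
\begin{equation}\label{eq:corners}
e_0:\ D^b(\gr B)/\cN\longrightarrow\Dgr(R),\qquad e_1:\ D^b(\gr B')/\cN'\longrightarrow\Dgr(R').
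\end{equation}
We also see that each of $D^b(\gr B)$ and $D^b(\gr B')$ is generated by the twists of its projective and simple modules.

Let $\cP\subset\cC(B)$ be the weighted dg category of bounded above complexes of finitely generated graded projective modules with bounded cohomology. Its homotopy category $\coh^{0,0}\cP$ is $D^b(\gr B)$. For $Y$ in $\cP$, the complex $\Hom_B(Y,G)$ is a weighted dg $B'^\flat$-module by~\eqref{eq:action}. Regrading it as in Section~\ref{sec:weights}, we get a weighted dg functor
\[
\Phi:\cP^\op\longrightarrow\cC(B')^\sigma,\qquad Y\longmapsto\Hom_B(Y,G).
\]
It induces an exact contravariant functor from $D^b(\gr B)$ to the derived category of graded $B'$-modules, which we also call $\Phi$. This is the Koszul duality functor of~\cite{BGS} in contravariant form. From the definition of $\sigma$ and from Theorem~\ref{thm:koszul} we have
\begin{equation}\label{eq:values}
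\Phi(Y(1))\cong(\Phi Y)(1)[-2],\qquad \Phi(Be_a)=e_aG\cong S'_a[a],\qquad \Phi(G^b)\cong B'e_b .
\end{equation}
In particular $\Phi$ takes values in $D^b(\gr B')$.

\begin{lemma}\label{lem:bound}
If $Z\in\gr B$ vanishes in all weights $\leq n$, then the cohomology of $\Phi Z$ lies in degrees $<-2n$.
\end{lemma}

\begin{proof}
Take a minimal projective resolution of $Z$. Its differentials have entries of positive length. By induction on $i$, every summand $Be_a(-j)$ of its $i$th term satisfies $2j+a\geq i+2(n+1)$. The cohomology of $\Phi Z$ is obtained by mapping this resolution to $S_0\oplus S_1[1]$. The above summand contributes one dimension in bidegree $(i-a,-j)$. After regrading, its cohomological degree is $i-a-2j\leq-2(n+1)$.
\end{proof}

\begin{proposition}\label{prop:duality}
The functor $\Phi:D^b(\gr B)^\op\to D^b(\gr B')$ is an equivalence, and it carries $\cN$ onto $\cN'$.
\end{proposition}

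\begin{proof}
We first show that
\begin{equation}\label{eq:ff}
\Hom(Y,Z)\longrightarrow\Hom(\Phi Z,\Phi Y)
\end{equation}
is bijective for all $Y$ and $Z$ in $D^b(\gr B)$. Fix $Y$ in $\cP$.

The quasi-isomorphism $B'e_b\to\Phi(G^b)$ sends $e_b$ to the inclusion $G^b\to G$. So the composite
\[
\Hom_B(Y,G^b)\longrightarrow\Hom_{B'}(\Phi G^b,\Phi Y)\longrightarrow\Hom_{B'}(B'e_b,\Phi Y)=e_b\Hom_B(Y,G)
\]
is the identity. Hence~\eqref{eq:ff} is bijective when $Z$ is a shift and twist of $S_b$. It is therefore bijective whenever $Z$ has finite dimensional cohomology.

In general, represent $Z$ by a bounded complex of finitely generated graded modules. Let $Z_{>n}$ be the subcomplex of elements of weight $>n$, so that $Z/Z_{>n}$ is finite dimensional. It suffices to show that
\[
\Hom(Y,Z_{>n}[i])=0\qquad\text{and}\qquad\Hom(\Phi Z_{>n},(\Phi Y)[i])=0
\]
for $i=0,1$ and $n$ large, since then $Z$ may be replaced by $Z/Z_{>n}$ on both sides of~\eqref{eq:ff}.

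The first group involves only finitely many terms of $Y$, independently of $n$. For large $n$ these terms are generated in weights $\leq n$, so the group vanishes. By Lemma~\ref{lem:bound}, the cohomology of $\Phi Z_{>n}$ lies in degrees at most $t-2n$, for a constant $t$ that depends only on $Z$. Since $\Phi Y$ has bounded cohomology, the second group also vanishes for large $n$. Thus $\Phi$ is fully faithful.

As $D^b(\gr B)$ is idempotent complete, the essential image of $\Phi$ is thick. By~\eqref{eq:values}, it contains all twists of the projective and the simple $B'$-modules. So $\Phi$ is an equivalence. Up to shifts and twists, it sends the generators $Be_0$ and $S_1$ of $\cN$ to the generators $S_0'$ and $B'e_1$ of $\cN'$.
\end{proof}

\subsection{The periodicity theorem}
By Proposition~\ref{prop:hyp}, the following result applies to $\Gr(2,5)$ and to the spinor tenfold.

\begin{theorem}\label{thm:main}
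Assume Hypotheses~\ref{hyp}. For every smooth $L$ there is a quasi-equivalence
\[
\cS(R)\ \simeq\ \cS(R')^\sigma .
\]
In particular, there is an exact equivalence $\Psi:\Dgr(R)\to\Dgr(R')$ with $\Psi\circ(1)\cong(-1)[2]\circ\Psi$, and $\Dper(\widehat R)$ is Morita equivalent to $\Dper(\widehat{R'})$.
\end{theorem}

\begin{proof}
Let $\overline{\cP}$ be the Drinfeld quotient of $\cP$ by the objects of $\cN$. The functor $Y\mapsto e_0Y$ sends $\cN$ to perfect complexes over $R$. By Proposition~\ref{prop:duality}, the functor $Y\mapsto e_1\Phi Y$ sends $\cN$ to perfect complexes over $R'$. So we have weighted dg functors
\[
\overline{\cP}\longrightarrow\cS(R),\qquad\qquad \overline{\cP}^{\,\op}\longrightarrow\cS(R')^\sigma .
\]
Both induce equivalences on $\coh^{0,0}$, by~\eqref{eq:corners} and Proposition~\ref{prop:duality}. Every object of $\overline{\cP}$ is joined to each of its shifts and twists by a closed invertible morphism, and these morphisms realize all bidegrees. So both functors are bijective on every $\coh^{i,j}$, and they are quasi-equivalences. Using Lemma~\ref{lem:standard}(3) we conclude that
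\[
\cS(R)\simeq\overline{\cP}\simeq\big(\cS(R')^\op\big)^\sigma\simeq\cS(R')^\sigma .
\]

Let $\Psi$ be the induced equivalence on $\coh^{0,0}$. We have natural isomorphisms
\[
\Hom(Y,Z(j)[i])\cong\Hom\big(\Psi Y,(\Psi Z)(-j)[i+2j]\big).
\]
Taking $(i,j)=(0,1)$, Yoneda's lemma gives $\Psi\circ(1)\cong(-1)[2]\circ\Psi$. The last assertion follows from~\eqref{eq:fold} and Lemma~\ref{lem:standard}(2).
\end{proof}

\subsection{Corollaries: Dimension, rationality and isomorphism type}
For the two varieties of Section~\ref{sec:two}, the theorem covers the seven families below and those obtained from them by exchanging $X$ and $X'$. When a section is empty, we give the Hilbert function of the Artinian ring $R'$.
\[
\begin{array}{c|c|l|l|c}
X&\dim L& X\cap\PP(L)& X'\cap\PP(L^\perp)&(d,d')\\ \hline
\Gr(2,5)&5&\text{elliptic quintic}&\text{elliptic quintic}&(2,2)\\
&6&\text{quintic del Pezzo surface}&5\text{ points in }\PP^3&(3,1)\\
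&7&\text{quintic del Pezzo threefold}&\text{empty, }(1,3,1)&(4,0)\\ \hline
\text{spinor}&8&\text{K3 surface of degree }12&\text{K3 surface of degree }12&(3,3)\\
&9&\text{Fano threefold of genus }7&\text{canonical curve of genus }7&(4,2)\\
&10&\text{Fano fourfold}&12\text{ points in }\PP^5&(5,1)\\
&11&\text{Fano fivefold}&\text{empty, }(1,5,5,1)&(6,0)
\end{array}
\]
Each of these rings has embedding codimension $c$, and its multiplicity is $5$ for $c=3$ and $12$ for $c=5$. A complete intersection of embedding codimension $c$ has multiplicity at least $2^c$. So none of the rings is a complete intersection.

\begin{corollary}\label{cor:dim}
There are complete Gorenstein isolated singularities over $\C$, neither a complete intersection, which have Morita equivalent $2$-periodic singularity categories, and such that one is a rational singularity of dimension $4$ and the other is a normal non-rational singularity of dimension $2$.
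\end{corollary}

\begin{proof}
Take the spinor tenfold and a general $L$ of dimension $9$. Both cones are normal, and their canonical modules are $R(-1)$ and $R'(1)$. A normal Cohen--Macaulay graded ring with an isolated singularity is rational if and only if its $a$-invariant is negative~\cite{Watanabe}. So $R$ is rational and $R'$ is not. Now apply Theorem~\ref{thm:main}.
\end{proof}

In the five families with $d\neq d'$, there is no $\C$-linear exact equivalence between the $\Z$-graded singularity categories of $\widehat R$ and $\widehat{R'}$, by~\cite[Corollary~1.6]{Kalck2}. Thus the regrading in Theorem~\ref{thm:main} cannot be removed.

\begin{corollary}\label{cor:K3}
There are non-isomorphic complete Gorenstein isolated singularities over $\C$, both of dimension $3$, embedding dimension $8$ and multiplicity $12$, whose $2$-periodic singularity categories are Morita equivalent.
\end{corollary}

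\begin{proof}
Take the spinor tenfold and a very general $L$ of dimension $8$, and let $Y$ and $Y'$ be the two sections. A general polarized K3 surface of degree $12$ is such a section~\cite{Mukai1}, so $Y$ has Picard number one. Let $h$ be its polarization. Mukai~\cite{Mukai3} identified $Y'$ with the moduli space of stable sheaves on $Y$ with Mukai vector $(2,h,3)$. For Picard number one, this moduli space is not isomorphic to $Y$ by~\cite{HLOY}.

The projectivized tangent cones of $\widehat R$ and $\widehat{R'}$ are $Y$ and $Y'$, so these rings are not isomorphic. Now apply Theorem~\ref{thm:main}.
\end{proof}

We can keep the $\Z$-grading if we allow one of the two rings to be a dg algebra. When $R'$ is Artinian, we view $R'^\flat$ as an ordinary dg algebra, with its generators in degree $2$. We define $\Dsg(R'^\flat)$ to be the dg quotient of the thick subcategory generated by $k$ by the thick subcategory generated by $R'^\flat$.

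\begin{corollary}\label{cor:dga}
Let $L$ be smooth of dimension $N-c$. Then the $\Z$-graded dg categories $\Dsg(\widehat R)$ and $\Dsg(R'^\flat)$ are Morita equivalent.
\end{corollary}

\begin{proof}
The category $\cS(R')^\sigma$ is the quotient of the category of weighted dg $R'^\flat$-modules with finite dimensional cohomology by the perfect ones. In the reduced bar complex of $R'^\flat$, a tensor of weight $-j$ has at most $j$ factors, and so it has cohomological degree at least $j$. Hence only finitely many weights occur in each degree. It follows that the complex $\RHom_{R'^\flat}(k,k)$ is the same whether it is computed with or without weights.

So forgetting weights is a Morita equivalence on the subcategories generated by $k$. It matches the subcategories generated by $R'^\flat$, and therefore it induces a Morita equivalence of the quotients. The result now follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:standard}(2).
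\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Two classical cases}
Our first example recovers an instance of Kn\"orrer's theorem, and our second recovers a known derived equivalence.

\begin{example}
Let $X=\PP^1\times\PP^1\subset\PP^3$, so that $(r,c)=(2,1)$, and let $X'$ be the dual quadric. Take $(T_0,T_1)=(\cO,\cO(1,0))$ and $(T_0',T_1')=(\cO(-1,0),\cO)$. On $X\times X'$, the form $w$ is the product of the pairing between the first factors and the pairing between the second factors. Taking these for $\tau_0$ and $\tau_1$, we obtain Hypotheses~\ref{hyp} as in Proposition~\ref{prop:hyp}. For a general line $L$ we have
\[
R=k[x]/(x^2),\qquad R'=k[x,y,z]/(x^2+yz),
\]
which is the simplest pair of rings related by Kn\"orrer periodicity.
\end{example}

\begin{example}
In the families with $\dim L=r$, both rings have $a$-invariant $0$. By Orlov's theorem~\cite{Orlov}, their graded singularity categories are the derived categories of the two sections. So Theorem~\ref{thm:main} contains the derived equivalence between Mukai dual K3 surfaces of degree $12$~\cite{Mukai3,Kuz05}. It says in addition that the equivalence can be chosen so that the degree shift on one side is inverse, up to $[2]$, to the degree shift on the other.
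\end{example}

\subsection{Artinian sections}
The last two examples illustrate Corollary~\ref{cor:dga}.

\begin{example}
Let $X=\Gr(2,5)$ and $\dim L=7$. Then $R'=k\oplus k^3\oplus k$, with multiplication given by a nondegenerate quadratic form on $k^3$. So $R'^\flat$ is the complex cohomology ring of the connected sum of three copies of $\C\PP^2$. Its singularity category is Morita equivalent to that of the completed cone over the quintic del Pezzo threefold.
\end{example}

\begin{example}
Let $f$ be a general cubic form in five variables. Its apolar algebra has Hilbert function $(1,5,5,1)$. Ranestad and Schreyer showed that this algebra is an Artinian linear section $R'$ of the cone over the spinor tenfold~\cite[Theorem~0.10]{RS}. The orthogonal section is a Fano fivefold $Y(f)$, whose variety of lines is the variety of presentations of $f$ as a sum of eight cubes~\cite[Theorem~0.8]{RS}.

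By Theorem~\ref{thm:main}, the stable category of graded modules over the apolar algebra of $f$ is equivalent to the graded singularity category of the cone over $Y(f)$. If the apolar algebra is placed in degrees $0,2,4,6$, then Corollary~\ref{cor:dga} gives the corresponding statement without weights.
\end{example}

\appendix
\section{}

Here we prove the two parts of Lemma~\ref{lem:bundles}.

\begin{proof}[Proof of Lemma~\ref{lem:bundles}(1)]
We use Bott's theorem~\cite{Bott} in the following form. Let $E$ be an irreducible homogeneous bundle of highest weight $\mu$, and let $\rho$ be half the sum of the positive roots. Consider the integers $\langle\mu+\rho,\alpha^\vee\rangle$, where $\alpha$ runs over the $\dim X$ positive roots that are not roots of the Levi subgroup. If one of these integers is zero, then $E$ has no cohomology. Otherwise $E$ has cohomology in exactly one degree, equal to the number of negative integers in the list. For our two varieties, replacing $E$ by $E(j)$ adds $j$ to every integer in the list.

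For $\Gr(2,5)$, the bundles $\cO$, $U^*$, $U$ and $\mathcal E nd_0\,U$ have the weights $(a,b,0,0,0)$ with
\[
(a,b)=(0,0),\quad(1,0),\quad(0,-1),\quad(1,-1).
\]
The corresponding integers are $a+2$, $a+3$, $a+4$, $b+1$, $b+2$ and $b+3$.

For the spinor tenfold, the same four bundles have $\mu+\rho$ equal to
\[
(4,3,2,1,0),\quad(5,3,2,1,0),\quad(4,3,2,1,-1),\quad(5,3,2,1,-1).
\]
The corresponding integers are the sums of two entries in different positions.

In both cases, the four sets of integers are the full intervals
\[
\{1,\dots,r-1\},\qquad\{1,\dots,r\},\qquad\{0,\dots,r-1\},\qquad\{0,\dots,r\}.
\]
A translate of an interval either contains zero or has constant sign. So no twist of these bundles has intermediate cohomology. Global sections exist only when the translate is positive, which requires $j\geq0$ for the first two bundles and $j\geq1$ for the last two. The pair $(X',U')$ is isomorphic to $(X,U)$, so the same holds on $X'$.
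\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bundles}(2)]
For $\Gr(2,5)$, the map $\tau_0$ is the pairing between a plane in $W$ and a plane in $W^*$. Its determinant is the pairing of their Pl\"ucker vectors, which is $w$. We let $\tau_1$ be the adjugate of $\tau_0$.

For the spinor tenfold, let $\langle\ ,\ \rangle$ be the bilinear form on $W$, and normalize Clifford multiplication on $V\oplus V^*$ by $vv'+v'v=\langle v,v'\rangle$. There is a bilinear form $\beta$ on $V\oplus V^*$ which satisfies $\beta(vs,t)=\beta(s,vt)$ for $v\in W$ and which puts $V$ and $V^*$ in duality~\cite{Chevalley}. A point of $X\times X'$ is represented by pure spinors $s\in V$ and $s'\in V^*$. Their annihilators in $W$ are the fibers of $U$ and $U'$, and $w=\beta(s,s')$. In these terms $\tau_0$ is the map $U'\subset W\to W/U\cong U^*$.

Define $\psi:W\to W$ by
\[
\langle\psi(v),v'\rangle=\beta(v'vs,\,s').
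\]
If $v\in U$, then $vs=0$, and so $\psi(v)=0$. If $v'\in U'$, then $\beta(v'vs,s')=\beta(vs,v's')=0$, and so the image of $\psi$ lies in $U'^\perp=U'$. Since $\psi$ is bilinear in $s$ and $s'$, it defines a map of bundles
\[
\tau_1:U^*\boxtimes\cO\longrightarrow\cO(1)\boxtimes U'(1).
\]
For $v\in U'$ and any $v'\in W$ we have
\[
\beta(v'vs,s')=\langle v,v'\rangle\,\beta(s,s')-\beta(v's,vs')=\langle v,v'\rangle\,w.
\]
Thus $\tau_1\tau_0=w$. The two bundles have the same rank, so $\tau_1=w\tau_0^{-1}$ on the dense open set where $w\neq0$. Hence $\tau_0\tau_1=w$ as well.
\end{proof}

\end{document}
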